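\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sk}{\mathsf k}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\tu}{\tilde u}
\newcommand{\Id}{\mathrm{Id}}
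\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Regularity of $W^{s,n/s}$-Harmonic Maps]{Self-Improving Inequalities and the Regularity of $W^{s,n/s}$-Harmonic Maps into Arbitrary Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that critical points of the conformally invariant Gagliardo energy of $W^{s,n/s}$, with values in an arbitrary smooth closed submanifold of Euclidean space, are H\"older continuous for every $n\ge1$ and $s\in(0,1)$. They gain both differentiability and integrability. No minimality, stationarity or symmetry of the target is assumed. The proof extends the nonlocal self-improving property of Kuusi--Mingione--Sire and Scott--Mengesha to equations whose defect is a measure. The defect is then removed by an iteration based on a nonlocal Pohozaev identity.
\end{abstract}

\maketitle

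\section{Introduction and Main Results}

Let $\Omega\subset\R^n$ be open and let $\cN\subset\R^M$ be a smooth compact submanifold without boundary. This paper concerns the regularity of weak solutions $u:\Omega\to\cN$ of
\begin{equation}\label{eq:main}
\Pi(u)(\mathcal Lu-g)=0,\qquad \mathcal Lu(x):=2\,\mathrm{p.v.}\!\int_\Omega\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{2n}}K(x,y)\,dy,
\end{equation}
where $\Pi(m)$ is the orthogonal projection onto $T_m\cN$. Throughout, $n\ge1$, $s\in(0,1)$ and $p=n/s$. When $K\equiv1$ and $g=0$, \eqref{eq:main} is the Euler--Lagrange system of the conformally invariant energy
\begin{equation}\label{eq:energy}
\iint\frac{|u(x)-u(y)|^{n/s}}{|x-y|^{2n}}\,dx\,dy
\end{equation}
among $\cN$-valued maps, and its solutions are called \emph{$W^{s,n/s}$-harmonic maps}. The system is critical: the normal part of $\mathcal Lu$ is only in $L^1$, and $W^{s,n/s}$ just fails to embed in $C^0$.

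The local prototype is H\'elein's theorem \cite{H} that weakly harmonic maps from a surface into any closed manifold are continuous. Da Lio and Rivi\`ere \cite{DR1,DR2} proved its analogue for \eqref{eq:energy} in the only quadratic case, $n=1$ and $s=1/2$. For the other values of $n$ and $s$, H\"older continuity was obtained by Schikorra \cite{S1} for spheres and by Mazowiecka and Schikorra \cite{MS1} for homogeneous targets. Recently Kim, Nowak and Sire \cite{KNS} treated sphere-valued solutions with measurable kernels and nonzero data. These results for $p\neq2$ rest on conservation laws generated by the symmetries of $\cN$. For general targets, Mazowiecka and Schikorra \cite{MS2} proved regularity of minimizers in homotopy classes when $p\ge2$, and they describe the regularity of critical points as a major open problem.

The usual substitute for symmetry is an antisymmetric potential, but this is not enough for superquadratic growth. For the different energy $\|(-\Delta)^{s/2}u\|_{L^p}^p$, Da Lio and Schikorra \cite{DS} need an extra Lorentz space hypothesis when $p>2$. Moreover, $n$-Laplace systems with antisymmetric potentials can have discontinuous solutions \cite{MaS,Sch}.

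We solve the problem for all $n$, $s$ and $\cN$. We assume that $K$ is measurable and
\begin{equation}\label{A1}
K(x,y)=K(y,x),\qquad\Lambda^{-1}\le K(x,y)\le\Lambda.\tag{A1}
\end{equation}
If $p>2$ we also assume that there are $\gamma>0$ and, for each $z\in\Omega$, a matrix $A_z$ with $|A_z|+|A_z^{-1}|\le\Lambda$ such that
\begin{equation}\label{A2}
\Big|K(x,y)-\frac{|x-y|^{2n}}{|A_z(x-y)|^{2n}}\Big|\le\Lambda\,(|x-z|+|y-z|)^\gamma.\tag{A2}
\end{equation}
This covers $K\equiv1$, H\"older continuous $K$, and the energy \eqref{eq:energy} on a Riemannian manifold written in a chart. On the data we assume
\begin{equation}\label{A3}
g\in L^q_{loc}(\Omega;\R^M)\quad\text{for some }q>1.\tag{A3}
\end{equation}
Write $\delta v=v(x)-v(y)$, $\Phi(\zeta)=|\zeta|^{p-2}\zeta$, $d\nu=|x-y|^{-2n}dx\,dy$, and
\[
\cA(u,\vp):=\iint_{\Omega\times\Omega}\Phi(\delta u)\cdot\delta\vp\;K\,d\nu .
\]

\begin{definition}
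A measurable map $u:\Omega\to\cN$ is a \emph{weak solution} of \eqref{eq:main} if $\delta u\in L^p(\Omega\times\Omega;\nu)$ and $\cA(u,\Pi(u)\vp)=\int g\cdot\Pi(u)\vp\,dx$ for all $\vp\in C_c^\infty(\Omega;\R^M)$.
\end{definition}

\begin{theorem}\label{thm:main}
Assume \eqref{A1} and \eqref{A3}, and if $p>2$ assume \eqref{A2}. There is $\ve_0>0$, depending only on $\texttt{data}=(n,s,q,\gamma,\Lambda,\cN)$, such that every weak solution of \eqref{eq:main} satisfies
\[
u\in W^{s+\ve_0,\,p+\ve_0}_{loc}(\Omega)\cap C^{0,\ve_0}_{loc}(\Omega).
\]
\end{theorem}

\begin{remark}
The range $p>2$ contains every case with $n\ge2$. Assumption \eqref{A2} is used only in the analysis of necks in Section \ref{sec:neck}, to obtain invariance under dilations at small scales.
\end{remark}

\subsection{Strategy of Proof}
Kuusi, Mingione and Sire \cite{KMS} observed that a nonlocal Caccioppoli inequality, read as a statement about a \emph{dual pair} of a function and a measure on $\R^{2n}$, improves the differentiability of solutions. Scott and Mengesha \cite{SM} extended this principle to operators with $p$-growth and double phase growth. It is our starting point. We use the scale invariant pair $(|\delta u|,\nu)$ and the energy measure
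\[
d\mu:=\Big(\int_\Omega\frac{|\delta u|^p}{|x-y|^{2n}}\,dy+|g(x)|\Big)dx .
\]

\begin{theorem}[Higher differentiability at small energy]\label{thm:eps}
Under the assumptions of Theorem \ref{thm:main} there are $\ve,\alpha_0,C>0$, depending only on $\texttt{data}$, such that if $B_0=B(x_0,r_0)\Subset\Omega$ and
\begin{equation}\label{eq:small}
r_0\le1,\qquad r_0^{n/q'}\|g\|_{L^q(B_0)}\le1,\qquad\mu(B_0)\le\ve^p,
\end{equation}
then
\[
\int_{\frac12B_0}\int_{\frac12B_0}\frac{|u(x)-u(y)|^p}{|x-y|^{2n+\alpha_0}}\,dx\,dy\le Cr_0^{-\alpha_0}\mu(B_0).
\]
\end{theorem}

For critical points the usual Caccioppoli inequality is not available. To each ball $B$ we attach a weighted energy $a(B)^p$ and a \emph{flux} $F(B)$, which is the size of $\mathcal Lu$ against bump functions on $B$. We then study the inequality
\begin{equation}\label{HR}
F(B)\le\ve_1\,a(2B)^{p-1}+R\,\mu(2B)^{1+1/p}\qquad\text{whenever }2B\subset B_0,\tag{$H_R$}
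\end{equation}
where $\ve_1$ is a small fixed constant. It implies self-improvement up to an error that vanishes with $R$. A discrete moving frame, in the spirit of \cite{H}, gives \eqref{HR} for some $R=R_0$, and the same construction suffices when $p\le2$.

For $p>2$ the main step is to show that $(H_R)$ implies $(H_{R/2})$. The obstruction is a long annulus, or \emph{neck}, on which $u$ runs slowly along a curve as a function of $\log|x|$. We show that the size of the flux is almost conserved along necks. Since the flux through very small balls tends to zero, it is then small at every scale. As in \cite{SU}, the conservation comes from a Pohozaev identity. The lack of such arguments for $p\ne2$ is emphasized in \cite{MS2}, and weak solutions are not known in advance to be stationary. We therefore compare $u$ with smooth radial approximate solutions, and prove the identity relative to them, much as in the relative entropy method \cite{D}. The comparison is a Caccioppoli estimate for a nonlocal energy with the two phases $2$ and $p$.

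\subsection{Consequences}

\begin{corollary}\label{cor}
Let $n\ge1$, $s\in(0,1)$, and let $\cN$ be any smooth closed submanifold of $\R^M$.
\begin{enumerate}
\item[(a)] Every finite energy critical point $u:\mathcal M\to\cN$ of \eqref{eq:energy} is locally H\"older continuous. Here $\mathcal M$ is $\R^n$ or a smooth closed Riemannian $n$-manifold, with the geodesic distance or the distance of an isometric embedding.
\item[(b)] Every critical point $u:\R^n\to\cN$ with energy at most $\ve^p$ is constant.
\end{enumerate}
\end{corollary}

Section \ref{sec:prelim} contains notation and elementary estimates. The self-improving inequality is proved in Section \ref{sec:cacc} and the flux estimates in Section \ref{sec:flux}. Necks are studied in Section \ref{sec:neck}. In Section \ref{sec:proof} we carry out the iteration and prove the results above.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ depend only on $\texttt{data}$. We fix a weak solution $u$ and a ball $B_0$ satisfying \eqref{eq:small}. The number $\ve\le1$ will be decreased finitely many times, depending only on $\texttt{data}$. All balls considered lie in $B_0$. The change of variables $x\mapsto x_1+rx$ with $r\le r_0$ replaces $g$ by $r^ng(x_1+r\,\cdot)$ and $r_0$ by $r_0/r$. It preserves all quantities defined below and all hypotheses except $r_0\le1$, which is needed only to ensure that \eqref{A2} is preserved. So we may normalize a given ball to be the unit ball.

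\subsection{Admissible Test Functions}
Let $\pi\in C_c^\infty(\R^M;\R^M)$ agree near $\cN$ with the nearest point projection, so that $D\pi=\Pi$ on $\cN$. Put $\Pi^\perp=\Id-\Pi$ and $\cQ(m,m')=\Pi^\perp(m)\Phi(m-m')$. For $m,m'\in\cN$ and $d=m-m'$ we have
\[
\Pi^\perp(m)d=\pi(m)-\pi(m-d)-D\pi(m)d .
\]
The right side and its $m$-derivative are $O(|d|^2)$, and its $d$-derivative is $O(|d|)$. Hence, for points of $\cN$,
\begin{equation}\label{eq:normal}
|\cQ(m,m')|\le C|d|^p,\qquad|\Pi^\perp(m_0)d|\le C(|m-m_0|+|m'-m_0|)\,|d| .
\end{equation}
If $p>2$ and $\bar d=\bar m-\bar m'$, then also
\begin{equation}\label{eq:Qlip}
|\cQ(\bar m,\bar m')-\cQ(m,m')|\le C\big(|d|^{p-1}|\bar d-d|+|\bar d-d|^p+|d|^p|\bar m-m|\big).
\end{equation}
Define
\[
f(x):=2\int_\Omega\cQ(u(x),u(y))\frac{K(x,y)}{|x-y|^{2n}}\,dy,
\]
and let $f_r$ be the same integral over $|x-y|\le r$. These functions are integrable and normal to $\cN$ at $u(x)$.

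\begin{lemma}\label{lem:test}
If $\vp$ is bounded, compactly supported in $\Omega$ and $\delta\vp\in L^p(\nu)$, then
\[
\cA(u,\vp)=\int(f+\Pi(u)g)\cdot\vp\,dx .
\]
\end{lemma}

\begin{proof}
Mollifications $\vp_j$ converge to $\vp$ boundedly a.e., and $\delta\vp_j\to\delta\vp$ in $L^p(\nu)$. Since $\delta(\Pi(u)\vp_j)=\Pi(u(x))\delta\vp_j+\delta(\Pi(u))\vp_j(y)$, the weak formulation holds for $\vp$. For $\psi=\Pi^\perp(u)\vp$, the function $\Phi(\delta u)\cdot\psi(x)$ is $\nu$-integrable by \eqref{eq:normal}. Symmetry then gives $\cA(u,\psi)=\int f\cdot\vp$.
\end{proof}

\subsection{Weighted Energies}
Fix $\beta=\min\{1-s,\,s/(2q')\}<1/2$. For $r\le r_0$ and a ball $B$ of radius $r$ set
\begin{gather*}
b_r(x):=\int_\Omega\min\Big\{\frac{|x-y|}r,\frac r{|x-y|}\Big\}^\beta\frac{|\delta u|^p}{|x-y|^{2n}}\,dy+\Big(\frac r{r_0}\Big)^\beta|g(x)|,\\
a(B):=\Big(\int_Bb_r\,dx\Big)^{1/p},\qquad a^*(B):=\sup_{B'\subset B}a(B').
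\end{gather*}
From the definitions,
\begin{equation}\label{eq:b}
b_\rho\le\max\Big\{\frac r\rho,\frac\rho r\Big\}^\beta b_r,\qquad\sum_{k\ge0}b_{2^{-k}r}\,dx\le C\,d\mu,\qquad a^*(B)\le\mu(B)^{1/p}\le\ve.
\end{equation}
Let $\cT(B)$ be the set of maps $\vp:\R^n\to\R^M$ that vanish outside $B$ and have Lipschitz constant at most $1/r$. The flux is
\[
F(B):=\sup_{\vp\in\cT(B)}|\cA(u,\vp)| .
\]
We write $u_r$ for the convolution of $u$ with a standard mollifier supported in $B(0,r)$.

\begin{lemma}\label{lem:basic}
For a.e.\ $x$ in \eqref{eq:holder} and \eqref{eq:moll1}, and for every $B=B(x,r)$ in \eqref{eq:moll2} and \eqref{eq:long},
\begin{gather}
\int_\Omega\min\Big\{1,\frac{|x-y|}r\Big\}\frac{|\delta u|^{p-1}}{|x-y|^{2n}}\,dy\le Cr^{-s}b_r(x)^{1/p'},\label{eq:holder}\\
|u(x)-u_r(x)|+r\sup_{B(x,r)}|\nabla u_r|\le Cr^sb_r(x)^{1/p}\qquad\text{if }B(x,2r)\subset B_0,\label{eq:moll1}\\
\dist(u_r(x),\cN)+|u_r(x)-u_{r/2}(x)|+r|\nabla u_r(x)|\le Ca(B),\label{eq:moll2}\\
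\int_B\int_{|y-y'|>r}\frac{|u(y)-u(y')|^p}{|y-y'|^{2n}}\,dy'dy+\int_B|g|\le Ca(B)^{p-1/2}.\label{eq:long}
\end{gather}
Moreover, for $\vp\in\cT(B)$ and $r/5\le\rho\le r$,
\begin{equation}\label{eq:trivial}
F(B)+\Big|\int f_\rho\cdot\vp\Big|\le Ca(B)^{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:holder} is H\"older's inequality, because $\beta(p-1)<\min\{n,p-n\}$. Estimates \eqref{eq:moll1} and \eqref{eq:moll2} follow from $\fint_{B(x,2r)}|\delta u|^pdy\le Cr^nb_r(x)$ and $\fint_B\fint_B|\delta u|^p\le Ca(B)^p$.

For \eqref{eq:long} let $a=a(B)>0$ and $T=a^{-1/s}\ge1$. Pairs at distance between $r$ and $Tr$ contribute at most $T^\beta a^p\le a^{p-1/2}$. Since $u$ is bounded, the remaining pairs contribute at most $CT^{-n}=Ca^p$. The number $g_B=\int_B|g|$ is bounded both by $(r_0/r)^\beta a^p$ and by $C(r/r_0)^{n/q'}$. Hence $g_B^{1+\beta q'/n}\le Ca^p$, and so $g_B\le Ca^{p-1/2}$.

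The bound for $F(B)$ follows by integrating \eqref{eq:holder} over $B$. Together with Lemma \ref{lem:test} and \eqref{eq:long}, it gives the bound for $f_\rho$.
\end{proof}

By \eqref{eq:moll2}, for small $\ve$ the maps $\pi(u_r)$ take values in $\cN$.

\section{The Caccioppoli Inequality and Self-Improvement}\label{sec:cacc}

The next result is the self-improving property of \cite{KMS,SM} in the presence of a measure defect. In place of their fractional Gehring lemma we use hole filling \cite{W} in the variable $|x-y|$. This is close to the commutator approach of \cite{S2}.

\begin{theorem}\label{thm:self}
There are $\ve_1,\alpha\in(0,1)$ with the following property. Let $B$ have radius $r$, let $2B\subset B_0$ and $\kappa\ge0$, and suppose that
\[
F(B')\le\ve_1a(2B')^{p-1}+\kappa\mu(2B')\qquad\text{whenever }2B'\subset2B .
\]
Then for $0<\rho\le r$,
\[
\int_Bb_\rho\,dx\le C\Big(\frac\rho r\Big)^\alpha a(2B)^p+C\big(\kappa\mu(2B)\big)^{p'}.
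\]
\end{theorem}

\begin{proof}
Let $r=1$ and $\Sigma=\kappa\mu(2B)$. Take a cutoff $0\le\eta\le1$ with $\eta=1$ on $B$, $\eta=0$ outside $\frac32B$ and $|\nabla\eta|\le2$. For $j\ge4$ put
\[
X_j:=\int\eta\,b_{2^{-j}}\,dx+2^{-\beta j}a(2B)^p .
\]
This sequence is bounded. By \eqref{eq:b} and $\beta<1/2$, we have $\int_{2B}(\eta+\rho)b_\rho\le CX_j$ for $\rho=2^{-j}$. We claim the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\sum_{i=j}^kX_i\le C_*\big(X_j+X_k+(k-j)\Sigma^{p'}\big),\qquad4\le j\le k .
\end{equation}

\noindent\emph{The terms at the end scales.} Let $\rho=2^{-j}$, $w=u-u_\rho$ and
\[
\mathrm I_j:=\cA(u,\eta w)-\iint_{|x-y|\le\rho}\eta(x)|\delta u|^pK\,d\nu .
\]
For $|x-y|\le\rho$ write $\delta(\eta w)=\eta(x)\delta u-\eta(x)\delta u_\rho+w(y)\delta\eta$. For $|x-y|>\rho$ use $|\delta(\eta w)|\le|\eta w|(x)+|\eta w|(y)$. Symmetry, \eqref{eq:holder} and \eqref{eq:moll1} give $|\mathrm I_j|\le C\int_{2B}(\eta+\rho)b_\rho\le CX_j$.

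\noindent\emph{The intermediate scales.} Let $\rho=2^{-i}$. Take a partition of unity $\{\phi_{B'}\}$ on $\frac32B$ with $|\nabla\phi_{B'}|\le C/\rho$, subordinate to balls $B'$ of radius $\rho$ whose doubles lie in $2B$ and have bounded overlap. By \eqref{eq:moll2}, the map $\phi_{B'}\eta(u_{\rho/2}-u_\rho)$ belongs to $C\eta_{B'}a(2B')\,\cT(B')$, where $\eta_{B'}=\inf_{2B'}\eta+\rho$. Since $\sum\eta_{B'}a(2B')^p\le CX_i$, the hypothesis yields
\[
|\cA(u,\eta(u_{\rho/2}-u_\rho))|\le C\ve_1X_i+C\Sigma X_i^{1/p}.
\]
Now
\[
\iint_{2^{-k}<|x-y|\le2^{-j}}\eta(x)|\delta u|^pK\,d\nu=\mathrm I_k-\mathrm I_j+\sum_{i=j}^{k-1}\cA\big(u,\eta(u_{2^{-i-1}}-u_{2^{-i}})\big).
\]
Summing geometric series shows that $\sum_{i=j}^kX_i$ is at most $C$ times the left side plus $C(X_j+X_k)$. Fixing $\ve_1$ small and using Young's inequality, we obtain \eqref{eq:cacc}, with $C_*\ge1$.

\noindent\emph{Self-improvement.} Let $\alpha=1/(4C_*)$, fix $l\ge4$, and set $\omega_i=2^{-\alpha|i-l|}$. Apply \eqref{eq:cacc} to the interval $\{i\ge4:\omega_i>y\}$ and integrate over $y\in(0,1)$. Since $1-2^{-\alpha}\le\alpha$,
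\[
\sum_i\omega_iX_i\le C_*\Big(2\alpha\sum_i\omega_iX_i+\omega_4X_4+C\Sigma^{p'}\Big).
\]
The sum is finite and can be absorbed. Hence $X_l\le C2^{-\alpha l}a(2B)^p+C\Sigma^{p'}$, and \eqref{eq:b} gives the result for all $\rho$.
\end{proof}

\section{Flux Estimates}\label{sec:flux}

\subsection{A Discrete Moving Frame}

\begin{proposition}\label{prop:frame}
If $\ve$ is small, there is $R_0=R_0(\texttt{data})$ such that
\[
F(B)\le\ve_1a(2B)^{p-1}+R_0\,a^*(2B)\mu(2B)\qquad\text{whenever }2B\subset B_0 .
\]
In particular $(H_{R_0})$ holds.
\end{proposition}

\begin{proof}
Let $B$ have radius $1$ and write $a=a(2B)$, $a^*=a^*(2B)$. For $x\in\frac32B$ and $k\ge3$ set
\[
d_k(x):=a(B(x,2^{2-k})),\qquad P_k:=\Pi(\pi(u_{2^{-k}})),\qquad Z_k:=P_kP_{k-1}\cdots P_3 .
\]
By \eqref{eq:b},
\begin{equation}\label{eq:dk}
d_k\le a^*,\qquad\sum_k2^{kn}\int_{\frac32B}d_k^p\,dx\le C\mu(2B).
\end{equation}
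Thus $W_0=\sum_kd_k$ has $L^p$ norm at most $C\ve$. In operator norm $|Z_k|\le1$, and $|Z_{k+1}-Z_k|\le|P_{k+1}-P_k|\le Cd_k$ by \eqref{eq:moll2}. So $Z_k\to Z$ a.e., with $Z=\Pi(u)Z$ and $|Z-\Pi(u)|\le CW_0$.

Let $x,y\in\frac32B$ with $2^{-j-1}<|x-y|\le2^{-j}$ and $j\ge3$. Put
\[
V:=\sum_{3\le k\le j}2^{k-j}d_k(x),\qquad W:=\sum_{k\ge j}(d_k(x)+d_k(y)),\qquad\xi_k:=P_k(x)\,\delta Z_k .
\]
Then $|\delta P_k|\le C2^{k-j}d_k(x)$ for $k\le j$, and $|\delta P_k|+|\delta u|\le CW$ for $k\ge j$. Let $P,\hat P$ denote $P_k(x),P_{k+1}(x)$, and let $Q,\hat Q$ denote $P_k(y),P_{k+1}(y)$. Since these are projections,
\begin{gather*}
\xi_{k+1}=\hat P\xi_k+\hat P(P-\hat Q)Q\,Z_k(y),\\
\hat P(P-\hat Q)Q=(\hat P-\hat Q)(\Id-\hat Q)(Q-\hat Q)-(\hat P-P)(\Id-P)(Q-P).
\end{gather*}
Hence $|\xi_{k+1}|\le|\xi_k|+Cd_k(y)|\delta P_{k+1}|+Cd_k(x)|\delta P_k|$. Summing in $k$,
\[
|\Pi(u(x))\delta Z|\le C\big(a|x-y|+a^*V+W^2\big).
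\]
Also $|\Pi^\perp(u(x))\delta Z|=|\Pi^\perp(u(x))Z(y)|\le C|\delta u|$. Minkowski's inequality, the discrete Young inequality and \eqref{eq:dk} give
\[
\iint V^p\,d\nu\le C\mu(2B),\qquad\iint W^{2p}\,d\nu\le C\sum_k2^{kn}\int d_k^{2p}\,dx\le C(a^*)^p\mu(2B),
\]
where we integrate over the pairs in $\frac32B$ with $|x-y|\le1/8$. On these pairs, therefore, $\delta Z\in L^p(\nu)$. Splitting $\delta Z$ into its tangential and normal parts, and using \eqref{eq:normal} and \eqref{eq:holder}, we get for $\vp\in\cT(B)$
\begin{equation}\label{eq:cov}
\iint|\Phi(\delta u)\cdot\delta Z\,\vp(y)|\,d\nu\le C\iint|\delta u|^{p-1}\big(a|x-y|+a^*V+W^2\big)d\nu\le Ca^p+Ca^*\mu(2B).
\end{equation}

The field $Z\vp$ is admissible and tangent, so $|\cA(u,Z\vp)|\le\int_B|g|\le Ca^{p-1/2}$. It remains to consider $\psi=(\Id-Z)\vp$. For $|x-y|\le1/8$ write $\delta\psi=(\Id-Z(x))\delta\vp-\delta Z\,\vp(y)$. For $|x-y|>1/8$ treat $\psi(x)$ and $\psi(y)$ separately. Since $\Id-Z=\Pi^\perp(u)+O(W_0)$, the terms not covered by \eqref{eq:cov} are bounded by
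\[
C\int_{\frac32B}\int_\Omega\min\{1,|x-y|\}\,\frac{|\delta u|^p+|\delta u|^{p-1}W_0(x)}{|x-y|^{2n}}\,dy\,dx\le Ca^{p-1/2}+C\ve a^{p-1},
\]
by \eqref{eq:long} and \eqref{eq:holder}. Thus $F(B)\le C\ve^{1/2}a^{p-1}+Ca^*\mu(2B)$.
\end{proof}

\subsection{The Short Range Interactions}

\begin{proposition}\label{prop:short}
Assume \eqref{HR}. If $B$ has radius $r$, $6B\subset B_0$ and $\vp\in\cT(B)$, then
\begin{align}
\Big|\int f_r\cdot\vp\Big|&\le Ca(6B)^p+CR\mu(6B)^{1+1/p},\label{eq:short}\\
F(B)&\le Ca(6B)^{p-1/2}+CR\mu(6B)^{1+1/p},\label{eq:strong}
\end{align}
with $C$ independent of $R$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:test} and \eqref{eq:long} it suffices to prove \eqref{eq:short}. Let $\kappa=R\mu(6B)^{1/p}$ and $\rho_k=\theta^kr$, with $\theta\le1/10$ to be fixed. We construct maps $\vp_k$ with $|\vp_k|\le1$ and Lipschitz constant at most $1/\rho_k$, starting from $\vp_0=\vp$.

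Given $\vp_k$, let $S_k=\{\vp_k\ne0\}$. Choose a maximal $\rho_k/2$-separated set $\{x_i\}\subset S_k$ and put $B_i=B(x_i,\rho_k)$. Call $B_i$ \emph{heavy} if $\kappa\mu(2B_i)>\theta a(5B_i)^{p-1}$. Define
\[
\vp_{k+1}:=\vp_k\min\Big\{1,\ \rho_k^{-1}\dist\Big(\cdot\,,\bigcup_{\rm heavy}3B_i\Big)\Big\}.
\]
If $B_i$ is heavy, all later centers lie outside $3B_i$. So the doubles of the heavy balls of all generations have bounded overlap. Consequently the numbers $h_k=\sum_{\rm heavy}\kappa\mu(2B_i)$, with the sum over generation $k$, satisfy $\sum_kh_k\le C\kappa\mu(6B)$.

Let $Y_k$ be the integral of $b_{\rho_k}$ over the $5\rho_k$-neighborhood of $S_k$. The balls $B_i$ cover the $5\rho_{k+1}$-neighborhood of $S_{k+1}$. If $B_i$ is not heavy, Theorem \ref{thm:self} gives $\int_{B_i}b_{\rho_{k+1}}\le C\theta^\alpha a(5B_i)^p$. If it is heavy, \eqref{eq:b} gives $\int_{B_i}b_{\rho_{k+1}}\le C_\theta\kappa\mu(2B_i)$. Since $\sum_ia(5B_i)^p\le CY_k$, we can fix $\theta$ so that $Y_{k+1}\le\frac12Y_k+Ch_k$. Hence $\sum_kY_k\le Ca(6B)^p+C\kappa\mu(6B)$.

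Finally, $f_{\rho_k}\to0$ in $L^1$, so
\[
\int f_r\cdot\vp=\sum_k\int(f_{\rho_k}-f_{\rho_{k+1}})\cdot\vp_{k+1}+\sum_k\int f_{\rho_k}\cdot(\vp_k-\vp_{k+1}).
\]
The $k$th term of the first sum is at most $CY_k$ in absolute value. By a partition of unity, $\vp_k-\vp_{k+1}$ is a sum of elements of $C\cT(5B_i)$, one for each heavy $B_i$. By \eqref{eq:trivial}, the $k$th term of the second sum is at most $Ch_k$ in absolute value.
\end{proof}

\section{Conservation of Flux along Necks}\label{sec:neck}

In this section $p>2$, and \eqref{HR} holds with $0<R\le R_0$. No constant depends on $R$. We fix a ball $B$ with $2B\subset B_0$ and $\mu(2B)>0$, normalized to be $B(0,1)$, and define
\begin{equation}\label{eq:lambda}
\lambda^{p-1}:=a(2B)^{p-1}+R\mu(2B)^{1+1/p},\qquad\sigma:=\lambda^{1/(16p)}.
\end{equation}
Note that $0<\lambda\le C\ve$. Theorem \ref{thm:self} and a covering argument give
\begin{equation}\label{eq:unif}
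\int_{\frac74B}b_\rho\,dx\le C\lambda^p\quad(\rho\le2),\qquad\text{hence}\qquad a^*(\tfrac74B)\le C\lambda .
\end{equation}
Set
\[
\ell:=\lceil\log^2\lambda\rceil,\qquad h:=e^{-\ell},\qquad L:=\ell^{C_0},
\]
where the integer $C_0=C_0(\texttt{data})$ is fixed in Lemma \ref{lem:comp}. We write $x\precsim y$ if $x\le\ell^Cy$, and $x=O_\ell(y)$ if $|x|\precsim y$. A quantity is \emph{negligible} if it is $O(e^{-c\ell})$. For small $\ve$, a negligible quantity is smaller than any fixed power of $\lambda$.

\subsection{Concentration Points and Necks}
Consider the balls $B'\subset2B$ with $\mu(B')\ge\sigma\mu(2B)$. Their radii are bounded below, since $\mu$ is absolutely continuous. Select such balls successively, each disjoint from the previous ones and with radius at most twice the infimum of the available radii. The process stops after at most $1/\sigma$ steps. Let $S$ be the set of selected centers. Every ball $B(x,\rho)$ of the family meets a selected ball of radius at most $2\rho$, so $\dist(x,S)\le3\rho$.

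Call $B(x,\rho)\subset\frac74B$ \emph{free} if $\dist(x,S)>3\rho$, and introduce the measure
\begin{equation}\label{eq:s}
\fs:=R(\sigma\mu(2B))^{1/p}\mu,\qquad\text{so that}\qquad\fs(2B)\le\sigma^{1/p}\lambda^{p-1}.
\end{equation}
Every ball $B'$ inside a free ball satisfies $R\mu(B')^{1+1/p}\le\fs(B')$. In particular, by \eqref{eq:strong},
\begin{equation}\label{eq:free}
F(B')\le C\lambda^{p-1/2}+C\fs(6B')\qquad\text{if $6B'$ is free.}
\end{equation}

Around $z\in S\cap\frac32B$ we use the coordinates $X=(t,\omega)\in\R\times\mathbb S^{n-1}$ given by $A_z(x-z)=e^{-t}\omega$. Fix a smooth nondecreasing $\chi$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=1$ for $t\ge1$. Put
\[
\chi_{z,j}(x):=\chi(t-j),\qquad J(z,j):=\iint\Phi(\delta u)\,\delta\chi_{z,j}\,K\,d\nu\in\R^M .
\]
A \emph{neck} consists of such a point $z$ and integers $10L\le t^-\le t^+$ for which $\{t^--4L\le t\le t^++4L\}$ contains no point of $S$. Its \emph{region} is $\cU=\{t^--3L\le t\le t^++3L\}$. For $x\in\cU$ we have $\dist(x,S)\ge|x-z|/2$, so $B(x,|x-z|/10)$ is free.

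\begin{proposition}\label{prop:neck}
For every neck,
\[
|J(z,t^-)|\le|J(z,t^+)|+\ell^C\big(\fs(\cU)+\lambda^{p-1+1/(4p)}\big).
\]
\end{proposition}

The proof occupies the rest of the section. Fix a neck and write $J(j)=J(z,j)$. For integers $j\in[t^-,t^+]$ define $\tau_j$ by
\[
\tau_j^{p-1}:=\fs(\{|t-j|\le3L\})+\lambda^{3p},\qquad\text{so that}\qquad\lambda^6\le\tau_j\le C\lambda .
\]
By \eqref{eq:trivial}, \eqref{eq:unif} and \eqref{eq:free},
\begin{equation}\label{eq:J}
|J(j)|\le Ca(B(z,\Lambda e^{-j}))^{p-1}\le C\lambda^{p-1},\qquad|J(j+1)-J(j)|\le C\lambda^{p-1/2}+C\tau_j^{p-1}.
\end{equation}

\subsection{The Equation on the Cylinder}
With $Y=(t',\omega')$ we have
\[
\frac{dx\,dy}{|A_z(x-y)|^{2n}}=\sk\,dX\,dY=:d\nu_0,\qquad\sk=(\det A_z)^{-2}\big(2\cosh(t-t')-2\omega\cdot\omega'\big)^{-n}.
\]
Let $\varrho=|t-t'|+|\omega-\omega'|$. Then $\sk$ is comparable to $\varrho^{-2n}$ for $|t-t'|\le1$ and to $e^{-n|t-t'|}$ otherwise. The function $\bar\sk(t-t')=\iint\sk\,d\omega\,d\omega'$ is even, and $\bar\sk(y)\le C|y|^{-n-1}$. Since $p>n$, the constant $c_*:=\int_\R|y|^p\bar\sk(y)\,dy$ is comparable to $1$.

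On $\cU$ define the smooth map
\[
\tu(x):=\pi\big(u_{h|x-z|}(x)\big).
\]
Until the end of Lemma \ref{lem:poh} we fix $j$, translate $t$ so that $j=0$, and write $\tau=\tau_j$ and $I_T=\{|t|\le T\}$. Unless stated otherwise, gradients and norms refer to $I_{2L}$ with the metric of the cylinder, and double integrals are over $I_{2L}\times I_{2L}$. Put
\begin{gather*}
[V]^p:=\iint|\delta V|^pd\nu_0,\qquad\cA_0(V,\vp):=\iint\Phi(\delta V)\cdot\delta\vp\,d\nu_0,\qquad J_0(V):=\iint\Phi(\delta V)\,\delta\chi\,d\nu_0,\\
f[V](X):=2\int_{I_{2L}}\cQ(V(X),V(Y))\,\sk\,dY,\qquad\|\vp\|_*:=\|\vp\|_\infty+[\vp]+h\|\nabla\vp\|_\infty+h^{1-s}\|\nabla\vp\|_p .
\end{gather*}

\begin{lemma}\label{lem:smooth}
We have
\begin{equation}\label{eq:tu}
\osc\tu+[\tu]\precsim\lambda,\qquad h\|\nabla\tu\|_\infty+h^{1-s}\|\nabla\tu\|_p\precsim\tau,\qquad|J(0)-J_0(\tu)|\precsim\tau^{p-1}.
\end{equation}
Moreover, for Lipschitz $\vp$ supported in $I_L$,
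\begin{equation}\label{eq:approx}
\Big|\cA_0(\tu,\vp)-\int f[\tu]\cdot\vp\,dX\Big|\precsim\tau^{p-1}\|\vp\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Cover $I_{2L+1}$ by at most $CL$ balls $B(x,|x-z|/20)$. Their doubles are free, so Theorem \ref{thm:self} and \eqref{eq:unif} give
\begin{equation}\label{eq:fine}
\int_{I_{2L+1}}b_{\rho|x-z|}(x)\,dx\precsim\tau^p\qquad\text{for }0<\rho\le\sqrt h .
\end{equation}
The proofs of \eqref{eq:moll1} and \eqref{eq:moll2} apply to the mollification defining $\tu$. Since $dX$ is comparable to $|x-z|^{-n}dx$, they give the gradient bounds in \eqref{eq:tu} and $\|u-\tu\|_p\precsim h^s\tau$. Therefore
\begin{equation}\label{eq:diff}
\iint_{\varrho\le h}|\delta\tu|^pd\nu_0\precsim\tau^p,\qquad\iint_{\varrho>\rho}|u-\tu|^p(X)\,d\nu_0\precsim(h/\rho)^n\tau^p .
\end{equation}
Telescoping with \eqref{eq:moll2} and \eqref{eq:unif} gives $\osc\tu\precsim\lambda$. This controls the part $\varrho\ge c$ of $[\tu]$. The rest is controlled by \eqref{eq:diff} and by \eqref{eq:unif}, applied to the $O(\ell)$ dyadic ranges of $\varrho$ between $h$ and $c$.

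To prove \eqref{eq:approx}, start from Lemma \ref{lem:test} and write $\int f\cdot\vp\,dx$ as a double integral of $\cQ$. The term with $g$ is a negligible multiple of $\|\vp\|_\infty$ by \eqref{eq:small}. So are the contributions of pairs with a point outside $I_{2L}$. We compare the remaining terms with those in \eqref{eq:approx} in three ranges.

\emph{The range $\varrho>\sqrt h$.} By \eqref{A2}, $K\,d\nu=(1+O(e^{-\gamma L}))\,d\nu_0$ on $I_{2L}\times I_{2L}$. By \eqref{eq:diff}, \eqref{eq:Qlip} and H\"older's inequality, replacing $u$ by $\tu$ also costs a negligible multiple of $\|\vp\|_*$.

\emph{The range $h<\varrho\le\sqrt h$.} Here the energies of both $u$ and $\tu$ are $\precsim\tau^p$, by \eqref{eq:fine} and \eqref{eq:diff}. So each term is $O_\ell(\tau^{p-1}[\vp]+\tau^p\|\vp\|_\infty)$.

\emph{The range $\varrho\le h$.} The terms with $\tu$ are bounded in the same way. By \eqref{eq:fine} and $\beta(p-1)<p-n$,
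\[
\iint_{\varrho\le h}(\varrho/h)^\beta|\delta u|^pd\nu_0\precsim\tau^p,\qquad\iint_{\varrho\le h}(\varrho/h)^{-\beta(p-1)}|\delta\vp|^pd\nu_0\le Ch^{p-n}\|\nabla\vp\|_p^p .
\]
H\"older's inequality then bounds the contribution to $\cA(u,\vp)$. For the term with $\cQ(u(x),u(y))$, decompose $\vp$ into elements of $C\|\vp\|_*\cT(B')$, where $B'=B(x,h|x-z|)$ and the balls $6B'$ have bounded overlap. On $B'$, the cutoff $\varrho\le h$ and the cutoff in \eqref{eq:short} differ only on pairs whose distance is comparable to the radius. Thus \eqref{eq:short} and \eqref{eq:fine} bound this term by
\[
C\|\vp\|_*\sum_{B'}\big(a(6B')^p+\fs(6B')\big)\precsim\tau^{p-1}\|\vp\|_* .
\]
This proves \eqref{eq:approx}. The same comparison of $\cA$ with $\cA_0$, with $\chi$ in place of $\vp$, gives the last estimate in \eqref{eq:tu}.
\end{proof}

\subsection{Model Necks}
Geodesics do not solve the equation on the cylinder exactly, because the energy involves the chordal distance of $\cN$. We correct them to high order.

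\begin{lemma}\label{lem:model}
Let $m\in\cN$ and $\xi\in T_m\cN$, with $\vt:=|\xi|\in[\lambda^2,\lambda^{1/2}]$. There is a smooth curve $v:[-2L,2L]\to\cN$, depending continuously in $C^1$ on $(m,\xi)$, with $v(0)=m$, $v'(0)=\xi$ and $|v''|\le C\vt^2$, such that
\begin{equation}\label{eq:model}
\cA_0(v,\vp)=\int(f[v]+\fr)\cdot\vp\,dX
\end{equation}
for all Lipschitz $\vp=\vp(t,\omega)$ supported in $I_L$. Here $f[v]$ and $\fr$ depend only on $t$, and on $[-L,L]$ they satisfy $\|f[v]\|_{C^1}\le C\vt^p$ and $\|\fr\|_{C^1}\le\lambda^{7p}$.
\end{lemma}

\begin{proof}
We look for $v(t)=\Gamma(\vt t)$, where $\Gamma:[-1,1]\to\cN$ has bounded derivatives of each order and $|\Gamma'|$ is close to $1$. For such $v$,
\[
\Phi(v(t)-v(t+y))=-\vt^{p-1}|y|^{p-2}y\,\Psi(\vt t,\vt y),\qquad\Psi(\varsigma,y):=\Phi\Big(\int_0^1\Gamma'(\varsigma+\theta y)\,d\theta\Big).
\]
The function $\Psi$ is smooth in the relevant range, because $L\vt$ is small. Hence
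\[
\mathcal L_0v(t):=\frac2{|\mathbb S^{n-1}|}\,\mathrm{p.v.}\!\int_{-2L}^{2L}\Phi(v(t)-v(t'))\,\bar\sk(t-t')\,dt'
\]
converges uniformly for $|t|\le L$. We have $\cA_0(v,\vp)=\int\mathcal L_0v\cdot\vp\,dX$ and $\Pi^\perp(v)\mathcal L_0v=f[v]$, so \eqref{eq:model} holds with $\fr=\Pi(v)\mathcal L_0v$.

Let $N_0=\lceil7p\rceil$ and expand $\Psi$ in its second variable to order $2N_0+2$. The range $|t-t'|\ge L$ is negligible, the even powers cancel, and $\partial_y\Psi(\cdot,0)=\frac12\Phi(\Gamma')'$. Thus, in $C^1([-L,L])$,
\[
\mathcal L_0v(t)=-\frac{c_*\vt^p}{|\mathbb S^{n-1}|}\Big(\Phi(\Gamma')'+\vt^2\mathcal R[\Gamma]\Big)(\vt t)+O(\vt^{p+2N_0+2}).
\]
Here $\mathcal R[\Gamma]$ is a polynomial in $\vt^2$ whose coefficients are smooth functions of finitely many derivatives of $\Gamma$, defined where $\Gamma'\ne0$.

Let $\Gamma_0$ be the geodesic with initial data $(m,\xi/\vt)$. Given $\Gamma_i$, let $\Gamma_{i+1}$ be the curve in $\cN$ with the same initial data that solves
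\[
\Pi(\Gamma_{i+1})\big(\Phi(\Gamma_{i+1}')'+\vt^2\mathcal R[\Gamma_i]\big)=0 .
\]
For the pair $(\Gamma_{i+1},\Phi(\Gamma_{i+1}'))$ this is a smooth first order equation on $T\cN$ away from the zero section, with a given small forcing term. By induction and Gronwall's inequality, for $i\le N_0$ the curves exist on $[-1,1]$, depend continuously on $(m,\xi)$, and satisfy $\Gamma_i-\Gamma_{i-1}=O(\vt^{2i})$ in every $C^k$. For $\Gamma=\Gamma_{N_0}$ we obtain $\fr=O(\vt^{p+2N_0+2})$ in $C^1$.
\end{proof}

For a model neck, $\delta v=\xi(t-t')+O(L\vt^2|t-t'|)$. Since $\int(\chi(t'+y)-\chi(t'))\,dt'=y$, it follows that
\begin{equation}\label{eq:v}
\tfrac12\vt|t-t'|\le|\delta v|\le2\vt|t-t'|,\qquad J_0(v)=c_*\Phi(\xi)+O(L\vt^p).
\end{equation}

\subsection{A Double Phase Comparison Estimate}
Given a model neck $v$, put $w=\tu-v$ and
\[
\fb:=(|\delta v|+|\delta w|)^{p-2}|\delta w|^2,\qquad\cB(T):=\iint_{I_T\times I_T}\fb\,d\nu_0,\qquad G(y):=\vt^{p-2}y^2+y^p .
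\]
We recall that $(\Phi(\delta\tu)-\Phi(\delta v))\cdot\delta w\ge c\,\fb$ and $|\Phi(\delta\tu)-\Phi(\delta v)|\le C(|\delta v|+|\delta w|)^{p-2}|\delta w|$. Distinguishing whether or not $y|t-t'|\le|\delta w|$, we get for $y\ge0$
\begin{equation}\label{eq:young}
|\Phi(\delta\tu)-\Phi(\delta v)|\,y\,|t-t'|\le C\fb+C|t-t'|^pG(y).
\end{equation}
Note that $\int|t-t'|^p\sk\,dY\le C$. Next let $\phi$ be supported in $I_{T+1}$, with $T\le L$ and $|\phi|\le1$. From \eqref{eq:Qlip} and $|\delta v|^{p-1}|\delta w||\phi|\le C\vt(\fb+|t-t'|^pG(|\phi|))$ we obtain, up to a negligible error,
\begin{equation}\label{eq:fdiff}
\int|f[\tu]-f[v]|\,|\phi|\,dX\le C(\vt+\|\phi\|_\infty)\cB(T+2\ell)+C\vt\int_{I_{T+1}}\big(G(|\phi|)+G(|w|)\big)dX .
\end{equation}

\begin{lemma}\label{lem:comp}
The constants $C_0$ and $C_2$ can be chosen so that the following holds. If
\begin{equation}\label{eq:large}
|J(0)|\ge\lambda^{p-1/2}+\ell^{C_2}\tau^{p-1},
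\end{equation}
then there is a model neck $v$ such that $\vt^{p-1}$ is comparable to $|J(0)|$ and
\begin{equation}\label{eq:comp}
\big|c_*\vt^{p-1}-|J(0)|\big|\precsim\lambda^p+\tau^{p-1},\qquad\|w\|_\infty\precsim\lambda,\qquad\cB(4\ell)+\int_{I_{4\ell}}G(|w|)\,dX\precsim\tau^p .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: matching position and flux.} Let $m_0=\pi(\fint_{I_1}\tu)$ and $\Pi_0=\Pi(m_0)$. By \eqref{eq:normal} and \eqref{eq:tu}, $|\Pi_0^\perp J_0(\tu)|\precsim\lambda^p$. Define $\xi_0\in T_{m_0}\cN$ by $c_*\Phi(\xi_0)=\Pi_0J_0(\tu)$. Then $c_*|\xi_0|^{p-1}=|J(0)|+O_\ell(\lambda^p+\tau^{p-1})$. If $C_2$ is large, depending on $C_0$, this is comparable to $|J(0)|$, and so $c\lambda^{3/2}\le|\xi_0|\le C\lambda$.

For $y,\zeta\in T_{m_0}\cN$ with $|y|\le\lambda^{1/2}$ and $|\zeta-\xi_0|\le|\xi_0|/2$, let $v$ be the model neck with $m=\pi(m_0+y)$ and $\xi=\Pi(m)\zeta$. By \eqref{eq:v},
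\[
\Pi_0\Big(\fint_{I_1}v-m_0\Big)=y+O(\lambda),\qquad\Phi^{-1}\big(\Pi_0J_0(v)/c_*\big)=\zeta+O(\lambda^{1/2}|\xi_0|).
\]
Brouwer's fixed point theorem gives $(y,\zeta)$ for which these two quantities equal $0$ and $\xi_0$. For this choice,
\begin{equation}\label{eq:match}
\Pi_0\fint_{I_1}w=0,\qquad\Pi_0\big(J_0(\tu)-J_0(v)\big)=0 .
\end{equation}
Moreover $|y|\le C\lambda$, which yields the first two estimates in \eqref{eq:comp}. By \eqref{eq:normal}, $|\Pi_0^\perp w|\precsim\lambda|w|$.

\emph{Step 2: Poincar\'e inequalities.} Let $I\subset I_{2L}$ be a band $\{t_1\le t\le t_2\}$ of length $|I|\ge1$, and let $(w)_I$ be the mean of $w$ on $I$. Then
\begin{equation}\label{eq:poinc}
\int_IG(|w-(w)_I|)\,dX\le C|I|^C\iint_{I\times I}\fb\,d\nu_0 .
\end{equation}
To see this, suppose first that $|I|=1$. Given $X,Y\in I$, at least half of the points of $I$ have a $t$-coordinate at distance at least $1/8$ from both $t$ and $t'$. On the pairs formed by such a point and $X$ or $Y$ we have $\fb\,\sk\ge cG(|\delta w|)$, by \eqref{eq:v}. The triangle inequality gives \eqref{eq:poinc}. Longer bands are handled by a chain of overlapping unit bands.

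By Step 1, $|(w)_{I_1}|\le\frac12\fint_{I_1}|w|$, so $|(w)_{I_1}|\le\fint_{I_1}|w-(w)_{I_1}|$. Hence, for $2\le T\le L$,
\begin{equation}\label{eq:w}
\int_{I_T}G(|w|)\,dX\precsim\cB(T),\qquad\|w\|_{L^\infty(I_{T-1})}\precsim\cB(T)^{1/p}+\tau .
\end{equation}
For the second estimate, telescope the means of $w$ over dyadic balls with radii between $h$ and $1$. There are $O(\ell)$ steps, each of size at most $C\cB(T)^{1/p}$, and $h\|\nabla w\|_\infty\precsim\tau$.

\emph{Step 3: the Caccioppoli inequality.} Let $4\ell\le T\le L-2\ell$ and $\cB^+=\cB(T+2\ell)+\tau^p$. Let $c_\pm$ be the mean of $w$ on $I^\pm=\{T-\ell\le\pm t\le T+\ell+1\}$. Take a cutoff $\eta(t)$ equal to $1$ on $I_T$ and $0$ outside $I_{T+1}$, and put
\[
\psi:=\eta w+(1-\eta)c_\pm\quad\text{for }\pm t\ge0,\qquad\vp:=\psi-c_--(c_+-c_-)\chi .
\]
Then $\vp$ is supported in $I_{T+1}$, and
\begin{equation}\label{eq:testpsi}
\cA_0(\tu,\psi)-\cA_0(v,\psi)=\big(\cA_0(\tu,\vp)-\cA_0(v,\vp)\big)+(c_+-c_-)\cdot\big(J_0(\tu)-J_0(v)\big).
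\end{equation}

On the left, pairs in $I_T\times I_T$ contribute at least $c\cB(T)$, and the other pairs with $|t-t'|>\ell$ are negligible. All remaining pairs with $\delta\psi\ne0$ lie in $I^\pm\times I^\pm$. There $\delta\psi=\eta(t)\delta w+(w(Y)-c_\pm)\delta\eta$, and the first term makes a nonnegative contribution. By \eqref{eq:young} and \eqref{eq:poinc}, up to a negligible error the left side is at least
\begin{equation}\label{eq:lower}
c\,\cB(T)-\ell^{C_1}\big(\cB(T+2\ell)-\cB(T-2\ell)\big).
\end{equation}
The integer $C_1$ does not depend on $C_0$, because $|I^\pm|=2\ell+1$. We now fix $C_0=C_1+4$.

On the right, \eqref{eq:tu} and \eqref{eq:w} give $\|\vp\|_*^p+\int G(|\vp|)\precsim\cB^+$, and $\|\vp\|_\infty\precsim\lambda$. By \eqref{eq:approx}, \eqref{eq:model} and \eqref{eq:fdiff}, the first term is $O_\ell(\tau^{p-1}(\cB^+)^{1/p}+\lambda\cB^+)$. By \eqref{eq:match}, only $\Pi_0^\perp(c_+-c_-)$ enters the second term. Its length is $\precsim\lambda\bar w$, where $\bar w=\fint_{I_{T+2\ell}}|w|$ satisfies $G(\bar w)\precsim\cB^+$. By \eqref{eq:young} with $y=\bar w$, the second term is $O_\ell(\lambda\cB^+)$.

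\emph{Step 4: the choice of $T$.} The nondecreasing function $\cB+\tau^p$ takes values in $[\lambda^{6p},1]$, so its logarithm varies by at most $\ell$. Hence one of the numbers $T=4i\ell$, $1\le i\le\ell^{C_1+2}$, satisfies
\[
\cB(T+2\ell)-\cB(T-2\ell)\le\ell^{-C_1-1}\cB^+ .
\]
For this $T$, \eqref{eq:testpsi} and \eqref{eq:lower} give
\[
\cB^+\le C\tau^p+(C\ell^{-1}+\ell^C\lambda)\cB^++\ell^C\tau^{p-1}(\cB^+)^{1/p}.
\]
Thus $\cB^+\precsim\tau^p$, and \eqref{eq:w} completes the proof.
\end{proof}

\subsection{The Pohozaev Identity}
For a smooth $\eta=\eta(t)$ that is constant near $\pm\infty$, put
\[
\sk_\eta:=-\partial_t(\eta(t)\sk)-\partial_{t'}(\eta(t')\sk)=-(\eta'(t)+\eta'(t'))\sk-(\eta(t)-\eta(t'))\partial_t\sk .
\]
Since $|\partial_t\sk|\le n\coth(|t-t'|/2)\,\sk$, we have $|\sk_\eta|\le C\|\eta\|_{C^1}\sk$. Define
\[
\cP(i):=\frac1p\iint_{|t-t'|\le\ell}|\delta\tu|^p\,\sk_{\chi(\cdot-i)}\,dX\,dY .
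\]
The integrand vanishes unless $t$ and $t'$ are within $\ell+1$ of $i$. Thus $\cP(i)$ is defined for all $i$ in the neck, independently of $j$.

\begin{lemma}\label{lem:poh}
Assume \eqref{eq:large} and let $\vt$ be as in Lemma \ref{lem:comp}. With $c_{**}=c_*^{1-p'}/p'$,
\begin{align}
\big|\cP(0)-c_{**}|J(0)|^{p'}\big|&\precsim\vt\lambda^p+\vt^{p-1}\tau,\label{eq:P1}\\
|\cP(0)-\cP(1)|&\precsim\vt\,\tau^{p-1}.\label{eq:P2}
\end{align}
\end{lemma}

\begin{proof}
Note that $\tau\le C\vt$ and $\vt\le C\lambda$. We have
\[
\tfrac1p|\delta\tu|^p=H+O(\fb),\qquad H:=\tfrac1p|\delta v|^p+\Phi(\delta v)\cdot\delta w .
\]
Integrating first at fixed $y=t-t'$, we find on the whole cylinder
\[
\iint|t-t'|^p\,\sk_\chi\,dX\,dY=\int_\R|y|^p\big(-2\bar\sk(y)-y\bar\sk'(y)\big)dy=(p-1)c_* .
\]
By \eqref{eq:comp} and H\"older's inequality, $\cP(0)=c_*\vt^p/p'+O_\ell(\vt^{p+1}+\vt^{p-1}\tau)$. With the first estimate in \eqref{eq:comp}, this is \eqref{eq:P1}.

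For \eqref{eq:P2} let $\eta=\chi-\chi(\cdot-1)$, which is supported in $[0,2]$. Then $\cP(0)-\cP(1)=\iint H\sk_\eta\,dX\,dY+O_\ell(\tau^p)$. We integrate by parts along $\mathcal D=\eta(t)\partial_t+\eta(t')\partial_{t'}$. The diagonal contributes nothing, because $H\sk$ and $(\mathcal DH)\sk$ are integrable and $|\mathcal D\varrho|\le C\varrho$. Now
\[
\mathcal DH=\big(\Phi(\delta v)+D\Phi(\delta v)\delta w\big)\cdot\delta(\eta v')+\Phi(\delta v)\cdot\delta(\eta\,\partial_tw).
\]
The first bracket differs from $\Phi(\delta\tu)$ by at most $C(|\delta v|+|\delta w|)^{p-3}|\delta w|^2$, and $|\delta(\eta v')|\le C|\delta v|$. Hence
\[
\cP(0)-\cP(1)=\cA_0(\tu,\eta v')+\cA_0(v,\eta\,\partial_tw)+O_\ell(\tau^p).
\]
Apply \eqref{eq:approx} to the first term, noting that $\|\eta v'\|_*\le C\vt$. Apply \eqref{eq:model} to the second, and integrate the term with $\fr$ by parts in $t$. This gives
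\[
\cP(0)-\cP(1)=\int\eta\,\big(f[\tu]\cdot v'+f[v]\cdot\partial_tw\big)dX+O_\ell(\vt\tau^{p-1}).
\]
The vectors $f[\tu]$ and $f[v]$ are normal to $\cN$ at $\tu$ and $v$ respectively. Therefore
\begin{align*}
f[\tu]\cdot v'&=f[\tu]\cdot(D\pi(v)-D\pi(\tu))v'\\
&=-f[v]\cdot D^2\pi(v)(w,v')+O\big(\vt^{p+1}|w|^2+\vt|w|\,|f[\tu]-f[v]|\big),\\
f[v]\cdot\partial_tw&=f[v]\cdot D^2\pi(v)(v',w)+f[v]\cdot\partial_t\big(\Pi^\perp(v)w\big).
\end{align*}
The terms that are linear in $w$ cancel, by the symmetry of $D^2\pi$. Since $|\Pi^\perp(v)w|\le C|w|^2$, an integration by parts bounds the contribution of the last term by $C\vt^p\int_{I_2}|w|^2$. By \eqref{eq:comp}, and \eqref{eq:fdiff} with $\phi=\eta w$ and $T=1$, all remaining terms are $O_\ell(\tau^p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
Let $\Delta=\fs(\cU)+\lambda^{p-1+1/(4p)}\le2\lambda^{p-1}$. Each $\tau_j^{p-1}$ is at most $\Delta$, and
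\begin{equation}\label{eq:sumtau}
\sum_j\tau_j^{p-1}\precsim\Delta\qquad\text{for any sum over at most $C\lambda^{-2p}$ distinct indices.}
\end{equation}
By \eqref{eq:J}, $J$ changes by $O_\ell(\Delta)$ over any $2\lambda^{-1/4}$ consecutive steps. So we may assume $t^+-t^->2\lambda^{-1/4}$. By \eqref{eq:sumtau} there are $j_1<j_2$, within $\lambda^{-1/4}$ of $t^-$ and $t^+$ respectively, such that
\begin{equation}\label{eq:ends}
\tau_{j_1}+\tau_{j_2}\precsim\lambda^{1+1/(4p)}.
\end{equation}
It suffices to show that $\mathsf J:=|J(j_1)|$ satisfies $\mathsf J\le|J(j_2)|+O_\ell(\Delta)$. We may assume $\mathsf J\ge\ell^{C_3}\Delta$, with $C_3$ a large constant.

We show by induction that $\mathsf J/2\le|J(j)|\le2\mathsf J$ for $j_1\le j\le j_2$. Suppose this holds on $[j_1,j)$. By \eqref{eq:J}, $|J(j)|$ is also comparable to $\mathsf J$. So \eqref{eq:large} holds at every $i\in[j_1,j]$, with $\vt$ comparable to $\mathsf J^{1/(p-1)}$. For these $i$, \eqref{eq:J} gives $a(B(z,\Lambda e^{-i}))^p\ge c\lambda^{2p}$. By \eqref{eq:b} the sum of the left sides is at most $C\mu(B_0)$, so $j-j_1\le C\lambda^{-2p}$.

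Now \eqref{eq:P2} and \eqref{eq:sumtau} give $|\cP(j)-\cP(j_1)|\precsim\mathsf J^{1/(p-1)}\Delta$. Using \eqref{eq:P1} at $j_1$ and at $j$, and dividing by $\mathsf J^{1/(p-1)}$, we obtain
\begin{equation}\label{eq:final}
\big||J(j)|-\mathsf J\big|\precsim\Delta+\mathsf J^{\frac{p-2}{p-1}}(\tau_{j_1}+\tau_j).
\end{equation}
The implicit power of $\ell$ does not depend on $C_3$. Since $\tau_i^{p-1}\le\Delta\le\ell^{-C_3}\mathsf J$, a large $C_3$ gives $\big||J(j)|-\mathsf J\big|\le\mathsf J/2$. This closes the induction. At $j=j_2$, the right side of \eqref{eq:final} is $O_\ell(\Delta)$, by \eqref{eq:ends} and $\mathsf J\le C\lambda^{p-1}$.
\end{proof}

\section{Removal of the Defect}\label{sec:proof}

\begin{theorem}\label{thm:halve}
Let $p>2$. If $\ve$ is small, depending only on $\texttt{data}$, then $(H_R)$ implies $(H_{R/2})$ for every $R\in(0,R_0]$.
\end{theorem}

\begin{proof}
Fix $B$ with $2B\subset B_0$. If $\mu(2B)=0$ then $F(B)=0$. Otherwise we use the notation of Section \ref{sec:neck}, and let $N=\#S\le1/\sigma$.

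Call an integer $j\ge20L$ \emph{quiet} if no distance between two points of $S$ lies in $[e^{-j-10L},e^{-j+10L}]$. At most $CLN^2$ nonnegative integers are not quiet. The quiet integers form at most $N^2$ maximal intervals $[t_i^-,t_i^+]$, and $t_{i+1}^->t_i^++20L$. The last interval is infinite, and we cut it at an arbitrarily large integer.

For each $i$, the set $S$ splits into \emph{clusters} of diameter less than $e^{-t_i^+-10L}$, at mutual distances greater than $e^{-t_i^-+10L}$. The clusters of level $i+1$ refine those of level $i$. Keep only the clusters of level one that meet $\frac54B$, together with their subclusters. Let $S_i$ contain one point from each kept cluster of level $i$. Then each $(z,t_i^-,t_i^+)$ with $z\in S_i$ is a neck. There are at most $N^3$ of these necks. Their regions are disjoint: for equal $i$ because the centers are separated, and for different $i$ because $\dist(\cdot,S)$ lies in disjoint ranges. Put $V_i^\pm=\sum_{z\in S_i}|J(z,t_i^\pm)|$. Proposition \ref{prop:neck} gives
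\begin{equation}\label{eq:necks}
\sum_i(V_i^--V_i^+)\precsim\fs(2B)+N^3\lambda^{p-1+1/(4p)}.
\end{equation}

Let $\vp\in\cT(B)$, set $t_0^+=0$, and consider the remainders
\[
\psi_0:=\vp\Big(1-\sum_{z\in S_1}\chi_{z,t_1^-}\Big),\qquad\psi_{z,i}:=\chi_{z,t_i^+}-\sum_{z'}\chi_{z',t_{i+1}^-}.
\]
Here $i$ is not the last level, $z\in S_i$, and $z'$ runs over the points of $S_{i+1}$ in the cluster of $z$. Each remainder is bounded by $1$ and has gradient at most $C/\dist(\cdot,S)$. A remainder of level $i\ge0$ is supported where $ce^{-t_{i+1}^-}\le\dist(\cdot,S)\le Ce^{-t_i^+}$.

Take a Whitney partition of unity of $\R^n\setminus S$, subordinate to balls $B'=B(x,\dist(x,S)/1000)$. At most $CLN^3$ of these balls meet the support of a remainder. Each of them meets a bounded number of supports, and the corresponding balls $6B'$ are free and have bounded overlap. We apply \eqref{eq:free} to each piece. Note also that, by \eqref{eq:trivial}, replacing $\vp\chi_{z,t_1^-}$ by $\vp(z)\chi_{z,t_1^-}$ produces a negligible error. We obtain
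\begin{equation}\label{eq:junctions}
\big(|\cA(u,\vp)|-V_1^-\big)+\sum_i(V_i^+-V_{i+1}^-)\precsim\fs(2B)+N^3\lambda^{p-1/2}.
\end{equation}

Add \eqref{eq:necks} and \eqref{eq:junctions}. The left side telescopes to $|\cA(u,\vp)|-V^+$, where $V^+$ belongs to the last interval. By Lemma \ref{lem:test}, $J(z,j)=\int(f+\Pi(u)g)\chi_{z,j}\,dx\to0$ as $j\to\infty$. So $V^+\to0$ as the cut tends to infinity. By \eqref{eq:lambda} and \eqref{eq:s},
\[
F(B)\le\ell^C\big(\sigma^{1/p}+\sigma^{-3}\lambda^{1/(4p)}\big)\lambda^{p-1}\le2\ell^C\lambda^{1/(16p^2)}\lambda^{p-1}.
\]
Since $\lambda\le C\ve$, for small $\ve$ this is at most $\min\{\ve_1,\frac12\}\lambda^{p-1}$. By \eqref{eq:lambda}, $(H_{R/2})$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
It is enough to find $\alpha_0>0$ such that
\begin{equation}\label{eq:decay}
\int_{\frac12B_0}b_\rho\,dx\le C(\rho/r_0)^{2\alpha_0}\mu(B_0)\qquad\text{for }0<\rho\le r_0 .
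\end{equation}
Indeed, the theorem follows on multiplying by $\rho^{-\alpha_0}$ and summing over $\rho=2^{-k}r_0$. The estimate is trivial for $\rho\ge r_0/16$.

If $p>2$, Proposition \ref{prop:frame} and Theorem \ref{thm:halve} give $(H_R)$ for $R=2^{-k}R_0$ and every $k$, hence for $R=0$. Theorem \ref{thm:self} with $\kappa=0$ yields \eqref{eq:decay}.

If $p\le2$, Proposition \ref{prop:frame} and Theorem \ref{thm:self} with $\kappa=R_0a^*(2B)$ give, for $B$ of radius $r\ge\rho$,
\begin{equation}\label{eq:sub}
\int_Bb_\rho\,dx\le C(\rho/r)^\alpha a(2B)^p+C\big(a^*(2B)\mu(2B)\big)^{p'}.
\end{equation}
Since $p'\ge p$ and $a^*\le1$, it follows that $a^*(\theta B)^p\le C(\theta^\alpha+\ve^p)a^*(2B)^p$ for $\theta\le1$. Fixing $\theta$ and $\ve$ small and iterating, we find $\alpha'>0$ with $a^*(B(x,r))\le C(r/r_0)^{\alpha'}$ for $x\in\frac12B_0$ and $r\le r_0/2$. Now cover $\frac12B_0$ by balls of radius $r=\frac14\sqrt{\rho r_0}$ whose doubles have bounded overlap. Summing \eqref{eq:sub} over this cover gives \eqref{eq:decay}.
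\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every point of $\Omega$ is the center of a ball satisfying \eqref{eq:small}. We may assume $\alpha_0<p-n$, and then Theorem \ref{thm:eps} gives $u\in W^{s+\alpha_0/p,\,p}_{loc}(\Omega)$. On a ball, $W^{t,p}\subset C^{0,t-n/p}$ for $n/p<t<1$ \cite[Theorem 8.2]{DPV}, so $u\in C^{0,\alpha_0/p}_{loc}(\Omega)$. Since $u$ is bounded, it also lies in $W^{s+\ve_0,p+\ve_0}_{loc}(\Omega)$ whenever $(s+\ve_0)(p+\ve_0)\le n+\alpha_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A critical point is a map for which the derivative of the energy along $\pi(u+y\vp)$ vanishes at $y=0$, for every smooth compactly supported $\vp$. On $\R^n$ this is our weak formulation with $K\equiv1$ and $g=0$.

On a closed manifold, let $\Omega$ be a small coordinate ball and let $\mathsf g_z$ be the metric tensor at $z$. Either distance equals $|\mathsf g_z^{1/2}(x-y)|\,(1+O(|x-z|+|y-z|))$, and the volume density is smooth. So \eqref{A1} and \eqref{A2} hold with $\gamma=1$ and $A_z$ a multiple of $\mathsf g_z^{1/2}$. Since $u$ is bounded, the interaction with $\mathcal M\setminus\Omega$ contributes a term $g\in L^\infty_{loc}(\Omega)$. Theorem \ref{thm:main} now gives (a).

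In (b), scaling removes the restriction $r_0\le1$ in Theorem \ref{thm:eps}. Letting $r_0\to\infty$ shows that $u$ is constant.
\end{proof}

\end{document}
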